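\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lem]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sa}{\mathsf{a}}
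\newcommand{\sbb}{\mathsf{b}}
\newcommand{\scc}{\mathsf{c}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A positively curved 6-manifold foliated by circles]{A POSITIVELY CURVED 6-MANIFOLD WITH A RIEMANNIAN FOLIATION BY CIRCLES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C12, 53C20, 53C21}
\keywords{Riemannian flow, aspherical foliations, positive sectional curvature, Berger's theorem}

\begin{abstract}
We construct a metric of positive sectional curvature on $\Sp^3\times\Sp^3$ for which the orbits of a locally free circle action form a Riemannian foliation. Hence Berger's theorem on zeros of Killing fields does not extend to Riemannian flows, and the fixed point theorem for isometric torus actions in positive curvature fails for $A$-foliations. Six is the lowest dimension in which this can happen.
\end{abstract}

\maketitle

\section{Main results}

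Much of what is known about compact manifolds of positive (sectional) curvature assumes that a torus acts by isometries. The first step in this theory is a theorem of Berger \cite{Berger}: on a compact, positively curved manifold of even dimension every Killing field has a zero. Thus every isometric torus action on such a manifold has a fixed point. The classification theorems of Grove and Searle \cite{GS} and of Wilking \cite{Wilking} start from this fact.

Galaz-Garc\'ia and Radeschi \cite{GR} observed that several theorems about torus actions depend only on the partition into orbits. They introduced \emph{$A$-foliations}, the singular Riemannian foliations with closed aspherical leaves, and extended to them classification results in dimensions $4$ and $5$. With the same motivation, Corro \cite{Corro} took up the homogeneity problem for $A$-foliations in codimension two, and proposed singling out those whose leaves are flat. To carry the theory of torus actions in positive curvature over to foliations in higher dimensions, one first needs to answer the following question.

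\begin{question}
Does every $A$-foliation on a compact, simply-connected, positively curved manifold of even dimension have a leaf which is a point?
\end{question}

The simplest case is that of a foliation by circles. Such a foliation is given by a smooth circle action \cite[Theorem~3.11]{GR}, but the action is only known to preserve the distances between the leaves. Our main result shows that the answer is negative already in this case.

\begin{theorem}\label{T:main}
Let the circle act on $\Sp^3\subset\C^2$ by $\zeta\cdot(z_1,z_2)=(\zeta^2z_1,\zeta^{-1}z_2)$, and diagonally on $\Sp^3\times\Sp^3$. There is a smooth Riemannian metric of positive sectional curvature on $\Sp^3\times\Sp^3$ for which the orbits of this locally free action form a Riemannian foliation.
\end{theorem}

\begin{corollary}\label{C:sharp}
The answer to the question is positive in dimensions $2$ and $4$. It is negative in dimension $6$, even for foliations with flat leaves.
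\end{corollary}

The closest positive result is due to Speran\c{c}a \cite[Theorem~1]{Speranca}: a compact positively curved manifold has no Riemannian foliation of odd codimension with \emph{bounded holonomy}, that is, with a uniform bound on the holonomy fields of unit initial length. He discusses in \cite{Speranca} a possible extension to unbounded holonomy. Theorem~\ref{T:main} shows that the hypothesis cannot be removed even for one-dimensional leaves, which is the case corresponding to Berger's theorem.

A manifold foliated by circles has Euler characteristic zero, so any example as in Theorem~\ref{T:main} contradicts Hopf's sign conjecture. That conjecture was disproved recently. Brendle and Hung \cite{BH} found a positively curved metric on $\Sp^2\times\Sp^2$, and Guo, Fang and Lu \cite{GFL} then found one on $\Sp^3\times\Sp^3$. Further constructions are due to Wulle \cite{Wulle} and to Deng, Hu and Li \cite{DHL}. Positively curved products of spheres whose projections onto factors are Riemannian submersions appear in \cite{CGS,Both}, and the relation with Speran\c{c}a's theorem is noted in \cite[Proposition~13.4]{Both}. The fibers of those projections are simply-connected spheres. What is new in Theorem~\ref{T:main} is the foliation by circles, which forces the transverse metric to be invariant under a circle acting without fixed points.

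From \cite{BH} we take the general strategy. One starts with a Cheeger deformation of the product metric \cite{Cheeger,Mueter}, minimizes the curvature transversally to the manifold of planes of zero curvature, and looks for a gain at second order. Our proof does not use the results of the recent papers just cited, and needs no computer calculation.

After a preliminary deformation, the planes of zero curvature are those tangent to the tori $C\times C$, where $C$ is a great circle. We find a circle-invariant perturbation which gains curvature on these tori, except when $C$ is a Hopf circle. This step dictates the weights $(2,-1)$. By Berger's theorem, no invariant perturbation can gain everywhere. On the remaining tori we gain curvature by changing the horizontal distribution of the foliation in a non-invariant way.

Two difficulties arise. First, the non-invariant perturbation gains nothing on a torus orthogonal to the orbits. We therefore tilt the orbits against these tori, keeping the tori flat and totally geodesic. Second, the two perturbations can cancel each other on some tori. We therefore open up the tori into flat surfaces which drift along the orbits. The mixed term then oscillates along each surface, and a change of the induced metrics removes it.

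Our action has isotropy $\Z_2$ along a $2$-torus, so the leaf space is an orbifold. We leave the following question open.

\begin{question}
Is there a Riemannian submersion with circle fibers from a compact, positively curved manifold of even dimension onto a manifold?
\end{question}

Section~\ref{S:prelim} collects some general formulas. In Section~\ref{S:background} we construct the background metrics, and in Section~\ref{S:gain} we estimate the curvature near their flat surfaces. The perturbations are built in Section~\ref{S:tensors}. We prove Theorem~\ref{T:main} and Corollary~\ref{C:sharp} in Section~\ref{S:proof}.

\section{Preliminaries}\label{S:prelim}

Throughout, $M=\Sp^3\times\Sp^3$ has points $(p,q)$ and unit product metric $g_0$, and $K$ is the action field of the circle action in Theorem~\ref{T:main}. We call a tensor \emph{invariant} if this action preserves it. We regard metrics as maps from vectors to covectors. Products of $1$-forms are symmetric, with $(\alpha\beta)(X,X)=\alpha(X)\beta(X)$.

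\subsection{Riemannian flows}
The orbits form a Riemannian foliation for a metric exactly when the quotient norm on $TM/\R K$ is invariant (see \cite{Molino,GW}).

\begin{lem}\label{L:flow}
Let $\check g$ be an invariant metric and $\hat\beta$ any $1$-form with $\hat\beta(K)>-1$. Then the orbits form a Riemannian foliation for the metric
\[
g'=\check g+2\,\check g(K,\cdot)\,\hat\beta+\check g(K,K)\,\hat\beta^2 .
\]
\end{lem}

\begin{proof}
We have $|X|_{g'}=|X+\hat\beta(X)K|_{\check g}$, so the quotient norms agree.
\end{proof}

\subsection{Surfaces under a change of metric}
Given a metric $g$ and a symmetric tensor $H$, define a covector depending quadratically on $X$ by
\[
\Gamma_H(X)(Y)=(\nabla_XH)(X,Y)-\tfrac12(\nabla_YH)(X,X).
\]
The connection $\nabla'$ of $g+H$ satisfies $\nabla'_XX-\nabla_XX=(g+H)^{-1}\Gamma_H(X)$. So if a submanifold is totally geodesic for $g$, its second fundamental form $\II$ for $g+H$ is the normal part of $(g+H)^{-1}\Gamma_H$. Expanding the definition gives
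\begin{equation}\label{E:product}
\Gamma_{2\alpha\beta}(X)=\alpha(X)\,\iota_Xd\beta+\beta(X)\,\iota_Xd\alpha+(\nabla_X\alpha)(X)\,\beta+(\nabla_X\beta)(X)\,\alpha .
\end{equation}
If $\nabla_XX=0$, then for every vector field $Y$ we also have
\begin{equation}\label{E:Lie}
\Gamma_H(X)(Y)=X\big(H(X,Y)\big)-\tfrac12(\mathcal L_YH)(X,X).
\end{equation}

All our flat surfaces will have the metric $\frac12d\theta^2+\frac25d\varphi^2$. The linearization of the Gauss curvature at this metric is
\[
L(H)=-\tfrac52\big(\partial_\theta^2H_{\varphi\varphi}-2\partial_\theta\partial_\varphi H_{\theta\varphi}+\partial_\varphi^2H_{\theta\theta}\big).
\]
It vanishes on symmetrized derivatives of $1$-forms. For a $1$-form $\eta$ with constant coefficients and functions $\psi$ and $v=v(\theta)$, we get
\begin{equation}\label{E:L}
L(\eta\,d\psi)=0,\qquad L(2v\,\eta\,d\varphi)=-5\,\eta(\partial_\varphi)\,\partial_\theta^2v .
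\end{equation}

\subsection{Cheeger deformations}\label{SS:Cheeger}
Identify $\mathfrak{so}(4)$ with $\Lambda^2\R^4$ by $\langle Ax,y\rangle=\langle A,x\wedge y\rangle$. Let $Q$ be the corresponding bi-invariant metric and $(A_j)$ an orthonormal basis. The diagonal action of $\SO(4)$ on $M$ has action fields $A^*=(Ap,Aq)$.

Let $\tilde g$ be any metric on an open subset of $M$. On the corresponding subset of $M\times\SO(4)$, take the metric which equals $a^*\tilde g+\frac12Q$ at $(x,a)$. Pushing forward its inverse shows that $(x,a)\mapsto ax$ is a Riemannian submersion onto the metric whose inverse is
\[
\tilde g^{-1}+2\sum_jA_j^*\otimes A_j^* .
\]
We call this metric the Cheeger deformation of $\tilde g$. No invariance of $\tilde g$ is needed. From now on $g$ denotes the Cheeger deformation of $g_0$. We let $\cC=g\,g_0^{-1}$ act on covectors, and hence on covariant tensors. Explicitly,
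\begin{equation}\label{E:C}
\cC\alpha=\alpha-2\,g\Big(\sum_j\alpha(A_j^*)A_j^*,\ \cdot\,\Big).
\end{equation}

\section{Flat surfaces in the background metrics}\label{S:background}

\subsection{The tori}
Let $C$ be an oriented great circle with unit speed parametrization $\gamma$. We also write $C$ for its plane and for the bivector $\gamma\wedge\dot\gamma$. On the torus $T_C=\{(\gamma(t_1),\gamma(t_2))\}$ put
\[
\theta=t_2-t_1,\qquad \varphi=\tfrac12(t_1+t_2),\qquad R=\partial_\varphi=C^* .
\]
The torus is the fixed point set of $\SO(C^\perp)$, so it is totally geodesic for $g_0$ and $g$. For both metrics its normal bundle is $N=C^\perp\oplus C^\perp$, and $g$ induces $\frac12d\theta^2+\frac25d\varphi^2$ on it. The map $\cC$ preserves the splitting into tangential and normal covectors, and on the former
\begin{equation}\label{E:Cinv}
\cC^{-1}dt_1=3dt_1+2dt_2,\qquad \cC^{-1}dt_2=2dt_1+3dt_2 .
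\end{equation}

Let $\cZ=\{(C,p,q)\mid p,q\in C\}$. This compact $6$-manifold is foliated by the tori. \emph{Reversal} of the orientation of $C$ is an involution of $\cZ$, which changes the signs of $\theta$ and $R$. The projection $\cZ\to M$ identifies $\{0<\theta<\pi\}$ with $M_{\mathrm{reg}}=\{q\neq\pm p\}$. The tangent planes of the tori form a submanifold $\cP_1$ of the Grassmann bundle of $M$, doubly covered by $\cZ$. Let $\cP_2$ be the submanifold of planes spanned by $(x,0)$ and $(0,y)$ with $p,x,q,y$ orthonormal.

\begin{lem}\label{L:zeros}
There is $c>0$ such that $\sec_g\geqslant c\,\dist(\cdot,\cP_1\cup\cP_2)^2$.
\end{lem}

\begin{proof}
Take $g_0$-orthonormal vectors $\xi=(\xi_1,\xi_2)$ and $\xi'=(\xi_1',\xi_2')$. Put $P=p\wedge\xi_1+q\wedge\xi_2$, and define $P'$ likewise. The horizontal lift of $g^{-1}g_0\xi$ is $(\xi,2P)$. By O'Neill's formula, the unnormalized curvature of the pair $g^{-1}g_0\xi$, $g^{-1}g_0\xi'$ is at least $k_0+2b^2$, where
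\[
k_0=|\xi_1\wedge\xi_1'|^2+|\xi_2\wedge\xi_2'|^2,\qquad b=|[P,P']| .
\]
The function $k_0$ is comparable to the squared distance from $\xi\wedge\xi'$ to the manifold of planes $(x,0)\wedge(0,y)$. On that manifold, $(P,P')=(p\wedge x,q\wedge y)$ defines, up to signs, a submersion onto the pairs of great circles. Taking self-dual and anti-self-dual parts identifies the oriented great circles with $\Sp^2\times\Sp^2$, and the bracket with a multiple of a pair of cross products. So on that manifold $b$ is comparable to the distance to the set where $P'=\pm P$ or $P'=\pm{*P}$. Since $b$ is Lipschitz, we get
\begin{equation}\label{E:nondeg}
k_0+b^2\geqslant c\,\dist(\xi\wedge\xi',\cP_1\cup\cP_2)^2 .
\end{equation}
Finally, $g^{-1}g_0$ fixes each plane in $\cP_1\cup\cP_2$.
\end{proof}

\subsection{Removing the second family}
Put $u=\langle p,q\rangle$, and for small $\kappa>0$ define an $\SO(4)$-invariant metric by
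\[
g_\kappa^{-1}=g^{-1}+2\kappa u\sum_jA_j^*\otimes(*A_j)^* .
\]
Along $T_C$ the added term lies in $N\otimes N$, because $(*C)^*$ vanishes there. So the tori are still totally geodesic, with the same induced metric and the same normal bundle.

\begin{lem}\label{L:chiral}
Given a neighborhood of $\cP_1$, for all sufficiently small $\kappa>0$ the metric $g_\kappa$ has positive curvature outside this neighborhood.
\end{lem}

\begin{proof}
By Lemma~\ref{L:zeros} it suffices to treat a fixed small neighborhood of $\cP_2$. The metric $g_\kappa$ is the quotient of the warped product $g_0+f_+^2Q_++f_-^2Q_-$ on $M\times\mathrm{Spin}(4)$. Here $Q_\pm$ are the restrictions of $Q$ to the two simple factors, and $f_\pm^{-2}=2(1\pm\kappa u)$. In the notation of the previous proof, the horizontal lift of $g_\kappa^{-1}g_0\xi$ is $(\xi,f_+^{-2}P_+,f_-^{-2}P_-)$. The unnormalized curvature of two such lifts is
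\begin{align*}
k_0&+\sum_\pm\Big(\tfrac14f_\pm^{-6}|[P_\pm,P'_\pm]|^2-f_\pm^{-4}|\nabla\log f_\pm|^2\,|P_\pm\wedge P'_\pm|^2\Big)\\
&-\sum_\pm f_\pm^{-3}\Big(|P'_\pm|^2\nabla^2f_\pm(\xi,\xi)-2\langle P_\pm,P'_\pm\rangle\nabla^2f_\pm(\xi,\xi')+|P_\pm|^2\nabla^2f_\pm(\xi',\xi')\Big)\\
&-f_+^{-2}f_-^{-2}\langle\nabla\log f_+,\nabla\log f_-\rangle\,|P_+\otimes P'_--P'_+\otimes P_-|^2 .
\end{align*}

Let $d$ be the distance from $\xi\wedge\xi'$ to $\cP_2$, and choose the basis so that $\xi_2,\xi_1'=O(d)$. At $d=0$ we have $u=0$, $|\nabla u|^2=2$ and $P'=\pm{*P}$, and both $du$ and $\nabla^2u$ vanish on the plane. So the first line is $k_0+2b^2+O(\kappa d^2)$, and the third line is $2\kappa^2+O(\kappa^2d)$. For the second line we use
\[
f_\pm^{-3}\nabla^2f_\pm=\mp\kappa\nabla^2u+O(\kappa^2)\,du^2,\qquad
\nabla^2u(\xi,\xi')=\langle\xi_1,\xi_2'\rangle+\langle\xi_1',\xi_2\rangle .
\]
Since $\langle P,*P\rangle$ and $\langle P',*P'\rangle$ are $O(d)$, that line equals $\pm2\kappa\langle\xi_1,\xi_2'\rangle+O(\kappa d^2)$. Moreover,
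\[
\langle[P,P']p,q\rangle=\langle Pp,P'q\rangle-\langle P'p,Pq\rangle=\langle\xi_1,\xi_2'\rangle+O(d^2),
\]
so $|\langle\xi_1,\xi_2'\rangle|\leqslant b+O(d^2)$. The total is therefore at least
\[
k_0+2b^2-2\kappa b+2\kappa^2-O(\kappa d^2+\kappa^2d)\geqslant k_0+b^2+\kappa^2-O(\kappa d^2+\kappa^2d).
\]
By \eqref{E:nondeg} this is positive when $d$ and $\kappa$ are small. O'Neill's formula finishes the proof.
\end{proof}

\subsection{Drifting flat surfaces}\label{SS:drift}
The circle acts on $\cZ$, and we keep the name $K$ for its action field. Let $\mu=\mu(C)$ be defined by the condition that the component of $K$ tangent to $T_C$ is $\mu R$. The function $\mu$ is invariant, and odd under reversal.

Fix a smooth even function $f$ on $\R/2\pi\Z$ which vanishes near $0$ and $\pi$ and satisfies $\int_0^\pi f=1$. Let $\Theta$ be a smooth even function on $\R$, to be fixed in Section~\ref{S:tensors}. For small $\delta>0$ put
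\[
V=\Theta'(\mu)K+\big(\Theta(\mu)-\mu\Theta'(\mu)\big)R,\qquad E=\partial_\theta+\delta f(\theta)V .
\]
The fields $E$ and $R$ on $\cZ$ commute and are odd under reversal. We call their integral surfaces, and the immersed images of these in $M$, the \emph{sheets}. Define an invariant metric on $M$ by
\[
\bar g^{-1}=g_\kappa^{-1}+2(E\otimes E-\partial_\theta\otimes\partial_\theta).
\]
It differs from $g_\kappa$ only on a compact subset of $M_{\mathrm{reg}}$.

\begin{lem}\label{L:drift}
The sheets are flat and totally geodesic for $\bar g$, with normal bundle $N$. In the coframe $(d\theta,d\varphi)$ of a sheet dual to $(E,R)$, the induced metric is $\frac12d\theta^2+\frac25d\varphi^2$, and $\bar g(K,\cdot)$ restricts to $\frac25\mu\,d\varphi$.
\end{lem}

\begin{proof}
We work on $M_{\mathrm{reg}}$. Let $\alpha$ be the $1$-form with $\alpha(R)=1$ which vanishes on $\partial_\theta$ and $N$. It is invariant and $\alpha(K)=\mu$. Since constant fields on the tori are $g_0$-geodesic, $\iota_Rd\alpha=\iota_{\partial_\theta}d\alpha=0$. It follows that $\alpha(V)=\Theta(\mu)$ and $\mathcal L_V\alpha=0$, so $\iota_Vd\alpha=-d\Theta(\mu)$. Hence $\bar\alpha=\alpha-\delta f\,\Theta(\mu)\,d\theta$ satisfies $\bar\alpha(E)=0$ and $\iota_Ed\bar\alpha=\iota_Rd\bar\alpha=0$.

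Now $\bar g^{-1}$ is the sum of $2E\otimes E+\frac52R\otimes R$ and a section of $N\otimes N$. So $\bar gE=\frac12d\theta$ and $\bar gR=\frac25\bar\alpha$. A constant combination $X$ of $E$ and $R$ thus has constant length and satisfies $\iota_Xd(\bar gX)=0$, which makes it geodesic. All the claims follow.
\end{proof}

We write $H|$ for the restriction of a tensor $H$ on $M$ to the sheets, viewed as a tensor along the foliation of $\cZ$. We write $\bar L$ for the operator $L$ on the sheets, in which $E$ replaces $\partial_\theta$. On a sheet, $dt_1$ and $dt_2$ stand for $d\varphi-\frac12d\theta$ and $d\varphi+\frac12d\theta$.

\begin{remark}\label{R:extend}
Suppose a smooth tensor along the sheets is preserved by reversal, and is of the form $H|$ near $\theta=0$ and near $\theta=\pi$. Then it is globally of the form $H|$. Indeed, over $M_{\mathrm{reg}}$ we extend it by zero on $N$, and we patch with a partition of unity in $\theta$.
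\end{remark}

\section{Curvature near the flat tori}\label{S:gain}

\subsection{The transverse minimum}
By Lemma~\ref{L:zeros} we can fix a closed tubular neighborhood $\cU\to\cP_1$ whose fibers are Euclidean disks on which $\sec_g$ has positive definite Hessian. The next lemma is a variant of the minimization in \cite[Section~2]{BH}. Its error is measured against the second fundamental form at the given point. We need this because our gain will be far from uniform.

\begin{lem}\label{L:Gauss}
For $z=(C,p,q)\in\cZ$ there is a quadratic form $\cQ$, continuous in $z$, on the $2$-jets at $z$ of normal-valued symmetric tensors along $T_C$, with the following property. Let $g'$ be a metric and $\Sigma$ a surface through $(p,q)$, with Gauss curvature $\cK$ and second fundamental form $\II$ for $g'$. Suppose $(g',\Sigma)$ is $C^\infty$-close to $(g,T_C)$. Then the minimum $\mathfrak m$ of $\sec_{g'}$ on the fiber of $\cU$ through $\Pi=T_{(p,q)}\Sigma$ satisfies
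\[
\mathfrak m=\cK+\cQ(\II)+o(1)\,|\II|^2+O\big(|d\cK|\,|\II|+|d\cK|^2\big).
\]
Here everything is evaluated at $(p,q)$, and $|\II|$ is the norm of the $2$-jet. Jets along $\Sigma$ and $T_C$ are compared in local frames, and $o(1)\to0$ uniformly in $z$ as $(g',\Sigma)\to(g,T_C)$.
\end{lem}

\begin{proof}
Let $D$ be the differential of $\sec_{g'}$ at $\Pi$ along the fiber, and let $S$ be the fiberwise Hessian of $\sec_g$ at the plane of $z$. Since $\sec_{g'}$ is uniformly convex on the fiber and $D$ is small,
\[
\mathfrak m=\sec_{g'}(\Pi)-\tfrac12S^{-1}(D,D)+o(1)|D|^2 .
\]
By the Gauss equation, $\sec_{g'}(\Pi)-\cK$ is a quadratic form in $\II$.

Let $X_1,X_2$ be an orthonormal basis of $\Pi$ and let $\nu$ be normal. The differential of $\sec_{g'}$ on the Grassmann bundle has three kinds of components. Those which tilt the plane are multiples of $\Rm(X_1,X_2,X_i,\nu)$, which are linear in $\nabla\II$ by the Codazzi equation. Those which move the point normally are $(\nabla_\nu\Rm)(X_1,X_2,X_2,X_1)$. The second Bianchi identity expresses them through the terms $(\nabla_{X_i}\Rm)(\nu,X_j,X_2,X_1)$. These are derivatives along $\Sigma$ of the components of the first kind, up to contractions of $\Rm$ with $\II$. Those which move the point along $\Sigma$ are the derivatives of $\sec_{g'}(T\Sigma)$, again up to such contractions.

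So $D$ is a linear function of the $2$-jet of $\II$, up to $O(|d\cK|+|\II|^2)$. Its coefficients converge as $(g',\Sigma)\to(g,T_C)$. Substituting their limits defines $\cQ$.
\end{proof}

\subsection{The gain at second order}
Let $H$ be a symmetric tensor on $M$, given along $T_C$ and vanishing on $T_C$. Where $\sin\theta\neq0$, the fields $A^*$ with $A\in C\wedge C^\perp$ trivialize $N$. For constant fields $X$ on $T_C$, define a normal covector by
\[
B[H](X)(A^*)=X\big(H(X,A^*)\big).
\]
It depends only on the mixed (tangential-normal) part of $H$. If $H$ extends to a tensor which vanishes on all nearby tori, then $B[H]=\Gamma_H$ by \eqref{E:Lie}, for each of the metrics $g_0$, $g$ and $g_\kappa$. Since $A\dot\gamma(t_1)=(Aq-\cos\theta\,Ap)/\sin\theta$, the inverse of $A\mapsto A^*$ has only a simple pole. So $B[H]$ is smooth on all of $T_C$ if $H$ is a smooth multiple of $\sin\theta$.

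For $y\in C^\perp$ define normal covectors, with simple poles at $\sin\theta=0$, by
\[
\tau_i(y)(A^*)=\langle y,A\dot\gamma(t_i)\rangle,\qquad i=1,2 .
\]
They satisfy
\begin{equation}\label{E:dtau}
X\big(\tau_i(y)(A^*)\big)=-dt_i(X)\,\langle y,A\gamma(t_i)\rangle .
\end{equation}
For $\sigma=(\sigma_1,\sigma_2)$ and $w=(w_1,w_2)$ in $C^\perp\oplus C^\perp$ put
\[
h_\sigma=2\sin\theta\,\big(dt_1\langle\sigma_1,dq\rangle-dt_2\langle\sigma_2,dp\rangle\big),\qquad
\tau_w=\tau_1(w_1)+\tau_2(w_2).
\]
Tangential forms are here extended by zero on $N$. Since $\sum_j\tau_i(y)(A_j^*)A_j=\dot\gamma(t_i)\wedge y$, formula \eqref{E:C} gives
\begin{equation}\label{E:Ctau}
\cC\tau_w=\tau_w-2\sin\theta\;g\big((-w_2,w_1),\cdot\big).
\end{equation}
Let $\lambda=\lambda_1dt_1+\lambda_2dt_2$ have constant coefficients. By \eqref{E:dtau} and \eqref{E:Ctau}, the tensor
\[
B(\sigma,w,\lambda)=B[\cC(h_\sigma+2\lambda\tau_w)]
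\]
is smooth on all of $T_C$. When applying $\cQ$ to it, we identify $N^*$ with $N$ by $g$.

\begin{prop}\label{P:gain}
There are smooth even functions $a_{ij},b_{ij},c_{ij}$ on $\R/2\pi\Z$ with the following property. Given $C,\sigma,w,\lambda$, put $\eta=\cC\lambda$,
\[
\sa=\sum a_{ij}(\theta)\langle\sigma_i,\sigma_j\rangle,\quad
\sbb=\sum b_{ij}(\theta)\langle\sigma_i,w_j\rangle,\quad
\scc=\sum c_{ij}(\theta)\langle w_i,w_j\rangle,
\]
and $k_*(\sigma,w,\lambda)=\sa\,d\varphi^2+2\sbb\,\eta\,d\varphi+2\scc\,\eta^2$. Then everywhere on $T_C$,
\[
L\big(k_*(\sigma,w,\lambda)\big)+\cQ\big(B(\sigma,w,\lambda)\big)\geqslant\tfrac1{20}\big(|\sigma_1+\lambda_2w_1|^2+|\sigma_2+\lambda_1w_2|^2\big).
\]
\end{prop}

\begin{proof}
We evaluate $\cQ$ by applying Lemma~\ref{L:Gauss} to a test metric near a point with $\sin\theta\neq0$. Extend $\sigma$ and $w$ smoothly to the nearby circles. On an open subset of $M_{\mathrm{reg}}$, consider the mixed tensor
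\[
H_0=2\,dt_2\,\tau_1(\sigma_1)+2\,dt_1\,\tau_2(\sigma_2)+2\lambda\tau_w .
\]
Let $g_s$ be the Cheeger deformation of $g_0+sH_0$.

\smallskip
\emph{Step 1: the curvature of $g_s$.} In $M\times\SO(4)$, with the metric of Section~\ref{SS:Cheeger}, consider the $3$-manifold $W=T_C\times\{\exp(t_0C)\}$. Every translate $a^*H_0$ vanishes on all the tori, so $W$ has the flat metric $dt_1^2+dt_2^2+\frac12dt_0^2$ for all $s$. Along $T_C$ the tensor $H_0$ is preserved by $\exp(t_0C)$. So \eqref{E:Lie} and \eqref{E:dtau} show that $W$ has second fundamental form $sB_0+O(s^2)$, where
\[
B_0=-\big(dt_1(dt_2\,\sigma_1+\lambda\,w_1),\ dt_2(dt_1\,\sigma_2+\lambda\,w_2)\big)
\]
takes values in $C^\perp\oplus C^\perp$. This tensor is parallel.

At $s=0$ the horizontal lift $\hat\Pi$ of the tangent plane of $T_C$ is spanned by $\partial_{t_1}+2\partial_{t_0}$ and $\partial_{t_2}+2\partial_{t_0}$. These vectors have Gram determinant $5$. Since $B_0(\partial_{t_1},\partial_{t_1})\perp B_0(\partial_{t_2},\partial_{t_2})$, the Gauss equation gives
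\[
\sec_s(\hat\Pi)=\tfrac{s^2}{20}\big(|\sigma_1+\lambda_2w_1|^2+|\sigma_2+\lambda_1w_2|^2\big)+O(s^3).
\]
By the Codazzi equation, the differential of $\sec_s$ at $\hat\Pi$, among the planes at the same point, is $O(s^2)$. The function $\sec_s-\sec_0$ is $O(s)$ in $C^2$, and $\sec_0\geqslant0$. Hence every plane at that point within distance $O(s)$ of $\hat\Pi$ has curvature at least $\sec_s(\hat\Pi)-O(s^3)$. The same holds on the nearby tori. By O'Neill's formula, this lower bound holds for $\sec_{g_s}$ on all planes within distance $O(s)$ of the given tangent plane of $T_C$.

\smallskip
\emph{Step 2: moving the tori.} Consider the normal field $Y=\cos\theta\,(\sigma_2,\sigma_1)$. Since $\SO(4)$ preserves the distribution $N$, each $[A^*,Y]$ is normal. Hence
\[
(\mathcal L_Yg_0)(X,A^*)=\langle\nabla_XY,A^*\rangle-\langle Y,\nabla_XA^*\rangle .
\]
With $y(t)=\langle\sigma_1,A\gamma(t)\rangle$, the contribution of $\sigma_1$ to this $1$-form in $X$ is
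\[
-\sin\theta\,y(t_2)(dt_2-dt_1)-\cos\theta\,\dot y(t_2)\,dt_2=\sin\theta\,y(t_2)\,dt_1-\dot y(t_1)\,dt_2 .
\]
The contribution of $\sigma_2$ is obtained by exchanging the factors. So the mixed part of $H_0+\mathcal L_Yg_0$ is $h_\sigma+2\lambda\tau_w$.

Along $T_C$ we have $[C^*,Y]=0$, so $\mathcal L_Y(g^{-1}-g_0^{-1})$ lies in $N\otimes N$. Therefore $H_1=\cC H_0+\mathcal L_Yg$, which vanishes on all the tori, has mixed part $\cC(h_\sigma+2\lambda\tau_w)$.

Inverting $g_s^{-1}$ gives $g_s=g+s\,\cC H_0+s^2H_2+O(s^3)$. For tangential $X$ we have
\begin{gather*}
H_2(X,X)=\langle\alpha,\cC\alpha-\alpha\rangle_{g_0},\\
\alpha=(\cC dt_2)(X)\,\tau_1(\sigma_1)+(\cC dt_1)(X)\,\tau_2(\sigma_2)+\eta(X)\,\tau_w .
\end{gather*}
Pull $g_s$ back by the time $s$ flow of $Y$. The result is
\[
g+sH_1+s^2\big(H_2+\tfrac12\mathcal L_Y(\cC H_0+H_1)\big)+O(s^3).
\]
In this metric $T_C$ has second fundamental form $sB(\sigma,w,\lambda)+O(s^2)$. By \eqref{E:Lie}, the restriction of the coefficient of $s^2$ to $T_C$ differs by the symmetrized derivative of a $1$-form from
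\[
k'(X,X)=H_2(X,X)-\big(B[\cC H_0]+B(\sigma,w,\lambda)\big)(X)(Y).
\]
So the Gauss curvature of $T_C$ is $s^2L(k')+O(s^3)$. We cut the perturbation off outside a neighborhood of our point and apply Lemma~\ref{L:Gauss}. The minimizing plane lies within $O(s)$ of the tangent plane. Step 1 then gives the asserted inequality where $\sin\theta\neq0$, with $k'$ in place of $k_*$.

\smallskip
\emph{Step 3: the form of $k'$.} The covector $\alpha$ has a simple pole, and $\cC\alpha-\alpha$ is a smooth multiple of $\sin\theta$ by \eqref{E:Ctau}. Both $B$-terms are smooth. So $k'$ is smooth on all of $T_C$, and the inequality holds everywhere by continuity.

The formulas show that $k'$ is the sum of a term quadratic in $\sigma$, of $\eta$ times a $1$-form bilinear in $(\sigma,w)$, and of $\eta^2$ times a function quadratic in $w$. The construction is equivariant under $\mathrm O(4)$. The subgroup $\mathrm O(C^\perp)$ forces the vectors to enter through their inner products. The subgroup $\mathrm O(C)$ forces the coefficients to be even functions of $\theta$ alone. Finally, $L$ vanishes on the product of $d\theta$ with any $1$-form whose coefficients depend only on $\theta$. Dropping such products from the first two terms gives $k_*$.
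\end{proof}

\section{Perturbations compatible with the foliation}\label{S:tensors}

\subsection{The amplitudes}
Let $e_1,e_2=ie_1,e_3,e_4=ie_3$ be the standard basis of $\R^4=\C^2$. The $1$-forms
\[
\omega^0=\langle ip,dp\rangle,\qquad \omega^1+i\omega^2=z_1dz_2-z_2dz_1
\]
are an orthonormal coframe of $\Sp^3$ dual to Killing fields. So $x_a=\omega^a(\dot\gamma)$ depends only on $C$. Put $r=(x_1^2+x_2^2)^{1/2}$. It vanishes exactly on the Hopf circles, where $x_0=\pm1$ and $\mu=x_0(2|z_1|^2-|z_2|^2)$.

For $v\in\R^4$ define $Jv\in C^\perp$ and $n(v)\in\R^4$ by
\[
\langle Jv,y\rangle=\det(\gamma,\dot\gamma,v,y),\qquad \langle n(v),y\rangle=\det(p,q,v,y).
\]
Thus $J$ is the projection $v\mapsto v^\perp$ onto $C^\perp$ followed by a quarter turn. On Hopf circles, $Jv=x_0\,iv^\perp$. The map $n(v)$ is smooth on $M$, and $n(v)=\sin\theta\,Jv$ on $T_C$. From now on $\sigma$ and $w$ denote the following functions of $C$:
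\begin{gather*}
\sigma_1=x_1Je_3-x_2Je_4,\qquad \sigma_2=x_2Je_3+x_1Je_4,\\
w_1=Jv_1,\quad w_2=Jv_2,\qquad\text{where } v_1=e_1,\ v_2=e_1+e_3 .
\end{gather*}
The circle acts on $\omega^1+i\omega^2$ with weight $1$ and on $z_2$ with weight $-1$. So the tensors
\begin{equation}\label{E:invariant}
\omega^1\otimes e_3-\omega^2\otimes e_4,\qquad \omega^2\otimes e_3+\omega^1\otimes e_4
\end{equation}
are invariant, and $\sigma$ is equivariant. In particular $|\sigma|$, like $r$, $x_0$ and $\mu$, is constant on each sheet. Under reversal $\sigma$ is even and $w$ is odd.

\begin{lem}\label{L:amplitudes}
There are $0<r_0<\frac12$ and $c_0>0$ such that:
\begin{enumerate}[(i)]
\item $r^2\leqslant2|\sigma|$ for all $C$;
\item $|w|\geqslant c_0$ if $r\leqslant r_0$;
\item if $r\leqslant r_0$ and $|\mu|\leqslant r_0$, then for all $l_1,l_2\in\R$,
\[
|\sigma_1+l_2w_1|^2+|\sigma_2+l_1w_2|^2\geqslant c_0(r^2+l_1^2+l_2^2).
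\]
\end{enumerate}
\end{lem}

\begin{proof}
We have
\[
|\sigma|^2=r^2\big(|e_3^\perp|^2+|e_4^\perp|^2\big)=r^2\big(|z_1(\gamma)|^2+|z_1(\dot\gamma)|^2\big).
\]
The last factor is at least $r^2/2$ by the Cauchy--Schwarz inequality, which gives (i). No complex line contains both $v_1$ and $v_2$, which gives (ii).

For (iii), fix $C$ and regard $(\sigma_1+l_2w_1,\sigma_2+l_1w_2)$ as a linear function of four free variables $x_1,x_2,l_1,l_2$. By compactness it suffices to show that this map is injective when $C$ has $r=\mu=0$. Then $|Je_3|^2=|z_1|^2=\frac13$ and $|Je_1|^2=\frac23$, so $\langle w_1,w_2\rangle\geqslant(2-\sqrt2)/3>0$. Also $Je_4=iJe_3$, so $\sigma_2=i\sigma_1$. An element of the kernel thus satisfies $l_1w_2=il_2w_1$. Pairing with $w_1$ gives $l_1=0$. Then $l_2=0$ and $x_1=x_2=0$.
\end{proof}

We now fix the even function $\Theta$ of Section~\ref{SS:drift}. We require that it vanishes near $0$, that $|\Theta'|\leqslant1$, and that $|\Theta'|=1$ outside $(-r_0,r_0)$.

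In the rest of the paper, estimates hold pointwise on $\cZ$, and also for any fixed number of derivatives along the sheets. Constants in $O(\cdot)$ are independent of all small parameters. Those in $O_\delta(\cdot)$ may depend on $\delta$.

\subsection{The first order terms}
A subscript $p$ or $q$ on a form on $\Sp^3$ denotes its pull-back to $M$ by the corresponding projection.

\begin{lem}\label{L:first}
There are an invariant symmetric tensor $h$ and a $1$-form $\beta$ on $M$, smooth in $(\kappa,\delta)$ near $(0,0)$, such that for $X$ tangent to the sheets:
\begin{enumerate}[(i)]
\item $h|=0$, $h(X,\cdot)=O(|\sigma|)$, and $\Gamma_h=B[\cC h_\sigma]+O\big((\kappa+\delta)|\sigma|\big)$, where $\Gamma$ refers to $\bar g$;
\item $\beta|=d\psi$ for a function $\psi=O(r)$ on $\cZ$, and for constant $\eta=\cC\lambda$,
\[
\eta(X)\,\iota_Xd\beta=B[\cC(2\lambda\tau_w)](X)+O\big(|\lambda|(r+\kappa+\delta)\big).
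\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $h$ be the image under $\bar g\,g_0^{-1}$ of
\[
h_0=2\omega^1_p\langle n(e_3),dq\rangle-2\omega^2_p\langle n(e_4),dq\rangle-2\omega^2_q\langle n(e_3),dp\rangle-2\omega^1_q\langle n(e_4),dp\rangle .
\]
It is invariant by \eqref{E:invariant}. The tensor $h_0$ vanishes on the tori and has mixed part $h_\sigma$. If $X$ is tangent to a sheet, then $g_0^{-1}\bar gX$ is tangent to a torus, by Lemma~\ref{L:drift}. So $h|=0$, and $h(X,\cdot)$ is $\sin\theta$ times a linear function of $\sigma$ with smooth coefficients.

Apply \eqref{E:Lie} with local fields $Y$ whose flows preserve the sheets, using the fields $A^*$ near $\theta=0,\pi$. Derivatives of $\sigma$ along the sheets are linear in $\sigma$, by equivariance. So $\Gamma_h$ is linear in $\sigma$, with coefficients smooth on $\cZ$ and in $(\kappa,\delta)$. At $\kappa=\delta=0$ it equals $B[\cC h_\sigma]$.

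(ii) On $\Sp^3$ put $\beta^v=\langle iv,p\rangle\,\omega^0+\langle v,dp\rangle$. Along $C$ this form is the differential of $\langle v,\gamma\rangle-x_0\langle iv,\dot\gamma\rangle$, a function which vanishes when $r=0$. So $\beta_0=\beta_p^{v_1}+\beta_q^{v_2}$ restricts on the tori to $d\psi$, where $\psi=O(r)$ is even under reversal. Put
\[
\beta=\beta_0+\delta f(\theta)\big(V\psi-\beta_0(V)\big)d\theta-2\,\bar g\big((-n(v_2),n(v_1)),\cdot\big).
\]
The last term vanishes on the sheets, and the middle term makes $\beta(E)=E\psi$. Thus $\beta|=d\psi$.

By smoothness it remains to check the formula in (ii) when $r=\kappa=\delta=0$. On a Hopf circle, $d\beta^v(\dot\gamma,y)=-\langle Jv,y\rangle$ for $y\in C^\perp$. So $d\beta_0(X,A^*)=X(\tau_w(A^*))$ by \eqref{E:dtau}. By \eqref{E:Ctau}, the last term of $\beta$ is $\cC\tau_w-\tau_w$, and it vanishes on all the tori. Hence $d\beta(X,A^*)=X\big((\cC\tau_w)(A^*)\big)$, as required.
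\end{proof}

\subsection{The second order terms}
Many tori meet along the diagonal and the antidiagonal of $M$, so their induced metrics cannot be prescribed freely. The following lemma is enough for our purposes.

\begin{lem}\label{L:second}
\begin{enumerate}[(i)]
\item Let $\sa=\sum a_{ij}(\theta)\langle\sigma_i,\sigma_j\rangle$, with $a_{ij}$ smooth and even. There is an invariant tensor $k$ on $M$ with $\bar L(k|)=\bar L(\sa\,d\varphi^2)$. It is a sum of products of two $1$-forms whose restrictions to the sheets are $O(r)$.
\item Let $v$ be a smooth function on $\cZ$ which is odd under reversal and vanishes at $r=0$. Suppose its restrictions to $\theta=0$ and to $\theta=\pi$ are linear combinations of the functions $\langle\sigma_i,Je_j\rangle$. Then some $1$-form on $M$ restricts on the sheets to $v\,d\varphi+d\psi'+\varrho$, where $\psi'$ vanishes at $r=0$ and $\varrho$ vanishes there to third order.
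\end{enumerate}
\end{lem}

\begin{proof}
Near the diagonal, let $m=(p+q)/|p+q|$. There the sheets are the tori, and $m=\gamma(\varphi)$. So the pull-back $\omega^a_m$ restricts to $x_a\,d\varphi$. For $e,e'\in\R^4$, the function
\[
G_{e,e'}=\langle e,e'\rangle-2\langle e,m\rangle\langle e',m\rangle
\]
has mean value $\langle Je,Je'\rangle$ along $C$. It therefore equals $\langle Je,Je'\rangle+\partial_\varphi\psi_{e,e'}$, where $\psi_{e,e'}(C,m)$ is the primitive of mean zero.

(i) The function $\sa$ is a sum of terms $a(\theta)x_ax_b\langle Je,Je'\rangle$ with indices $a,b\in\{1,2\}$ and an even coefficient $a(\theta)$. To such a term we assign the tensor
\[
\Big(a(0)\,G_{e,e'}+\frac{a(\theta)-a(0)}{\sin^2\theta}\,\langle n(e),n(e')\rangle\Big)\,\omega^a_m\,\omega^b_m .
\]
It is smooth near the diagonal, because the quotient is a smooth even function of $\theta$. The sum of these tensors is invariant by \eqref{E:invariant}. It restricts to $\sa\,d\varphi^2+d\psi'\,d\varphi$, where $\psi'$ is invariant and lies in the ideal $(x_1,x_2)^2$. The map $(p,q)\mapsto(p,-q)$ gives the same statement near the antidiagonal. We cut off $\psi'$ by a function of $\theta$ and apply Remark~\ref{R:extend} to $\sa\,d\varphi^2+d\psi'\,d\varphi$. Since $x_1,x_2$ are smooth on $M_{\mathrm{reg}}$, the resulting $k$ is a sum of products as stated. The claim now follows from \eqref{E:L}.

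(ii) Near the diagonal, a combination of the forms $G_{e,e'}\,\omega^a_m$ with $a\in\{1,2\}$ restricts to $v|_{\theta=0}\,d\varphi+d\psi'$, with $\psi'$ vanishing at $r=0$. It remains to treat $v-v|_{\theta=0}$.

The functions $u_a=\theta x_a$, for $a=0,1,2$, are smooth on $M$ near the diagonal. Near $r=0$ and for $x_0>0$, we use coordinates $(m,u_0,y_1,y_2)$ on $\cZ$, where $y_a=x_a/x_0$. In these coordinates $v-v|_{\theta=0}=x_0u_0\,G(m,u_0,y)$ for a smooth function $G$. For $a,b\in\{1,2\}$, the forms
\[
x_0u_0\,d\varphi,\qquad x_0u_0y_a\,d\varphi,\qquad x_0u_0y_ay_b\,d\varphi
\]
are the restrictions of $u_0\omega^0_m$, $u_0\omega^a_m$ and $u_a\omega^b_m$. Expanding $G$ to second order in $y$ thus gives a smooth $1$-form near the diagonal which restricts to $(v-v|_{\theta=0})\,d\varphi+\varrho$. The error $\varrho$ vanishes to third order at $r=0$; by reversal this also holds where $x_0<0$. We argue in the same way near the antidiagonal, cut off $\psi'$ and $\varrho$ by functions of $\theta$, and apply Remark~\ref{R:extend}.
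\end{proof}

\section{The positively curved metric}\label{S:proof}

We use four positive parameters $\kappa,\delta,\eps,s$. They are chosen small in this order, each depending on the previous ones. The symbol $o(1)$ denotes a quantity which such a choice makes as small as we wish, uniformly on $\cZ$. Put
\[
\rho=|\sigma|+\eps(|\mu|+s^3),\qquad \Delta=r+|\mu|+s^3 .
\]
The gain in curvature will be comparable to $s^2\rho^2>0$. We have
\begin{equation}\label{E:scales}
r^2=O(\rho),\qquad \sqrt\eps\,r=O(\rho),\qquad \Delta=O(\rho/\eps).
\end{equation}
The first estimate is Lemma~\ref{L:amplitudes}(i). For the second, if $|\mu|\geqslant r_0$ we use $2\sqrt\eps\,r\leqslant\eps+r^2$. Otherwise $r=O(|\sigma|)$, by parts (i) and (iii) of that lemma. The third estimate follows from the second. In particular, both $O_\delta(\eps r)$ and $O_\delta(s\Delta)$ are $o(1)\rho$, and $O_\delta(s\Delta^2)$ is $o(1)\rho^2$.

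\subsection{Tilting the orbits}
Let $\upsilon$ be an invariant $1$-form on $M$ which equals $d\arg z_1(p)$ where $|z_1(p)|\geqslant\frac12$. Put
\[
g_1=\bar g+s^3\upsilon^2,\qquad \eta_1=g_1(K,\cdot),\qquad \eta=\tfrac25\mu\,d\varphi+2s^3x_0\,dt_1 .
\]
The form $\eta$ has constant coefficients on each sheet. By \eqref{E:Cinv}, $\eta=\cC\lambda$ with
\begin{equation}\label{E:lambda}
\lambda_1=\mu+6s^3x_0,\qquad \lambda_2=\mu+4s^3x_0 .
\end{equation}
Thus $|\lambda|$ is comparable to $|\mu|+s^3$ when $r\leqslant r_0$.

Let $\cK_1$ be the Gauss curvature of the sheets for $g_1$. We claim that
\begin{equation}\label{E:tilt}
\Gamma_{\upsilon^2}=O(\Delta),\qquad \eta_1|=\eta+O(s^3\Delta),\qquad \cK_1=O(s^3\Delta^2).
\end{equation}
This is clear outside a fixed neighborhood of $\{r=\mu=0\}$. In a small such neighborhood the sheets are the tori and $|z_1(p)|>\frac12$. There $d\upsilon=0$, $\upsilon(K)=2$, and $\upsilon|=y(t_1)\,dt_1$ with $y=x_0+O(r)$. This gives the second estimate, and the first by \eqref{E:product}. Moreover $\partial_{t_2}$ is a Killing field of constant length for the metric induced by $g_1$, so $\cK_1=0$ there.

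\subsection{Averaging the mixed term}
Put
\[
\phi=\langle\sigma_1,w_1\rangle+\langle\sigma_2,w_2\rangle,\qquad \chi=\Theta'(\mu)^2\in[0,1].
\]
The function $\langle\sigma_i,Je\rangle$ depends linearly and equivariantly on $e\in\R^4$. Since the circle has no fixed vector in $\R^4$, we can write $\phi=\sum\phi_j$ over $j=\pm1,\pm2$, with $K\phi_j=ij\phi_j$. Each $\phi_j$ is a complex linear combination of the functions $\langle\sigma_l,Je\rangle$. The function $\Lambda(\theta)=\theta/\pi-\int_0^\theta f$ is odd and $2\pi$-periodic, and vanishes at $0$ and $\pi$. Define
\[
\hat\phi_j=\phi_j\exp\big(ij\delta\,\Theta'(\mu)\Lambda(\theta)\big),\qquad
v=-\frac{\pi^2}{20\,\delta^2}\sum_j\frac{\hat\phi_j}{j^2}.
\]
Then $v$ is real, satisfies $Rv=0$, and fulfills the hypotheses of Lemma~\ref{L:second}(ii). Since $E\hat\phi_j=ij\delta\,\Theta'(\mu)\hat\phi_j/\pi$, we obtain
\begin{equation}\label{E:v}
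E^2v=\tfrac1{20}\chi\sum_j\hat\phi_j=\tfrac1{20}\chi\big(\phi+O(\delta|\sigma|)\big).
\end{equation}

\subsection{Definition of the metric}
Let $\sa,\sbb,\scc$ be the functions on $\cZ$ which Proposition~\ref{P:gain} associates with $\sigma$ and $w$. Take $h$ and $\beta$ from Lemma~\ref{L:first}. Take $k$ from Lemma~\ref{L:second}(i), and let $\beta'$ be the form given by Lemma~\ref{L:second}(ii) for $\sbb+v$. Thus
\[
\beta'|=(\sbb+v)\,d\varphi+d\psi'+O_\delta(r^3)=O_\delta(r).
\]
The set $\{r=0\}\subset\cZ$, modulo reversal, embeds in $M$ as $\{q\in\C p\}$. As $\scc$ is even under reversal, there is a smooth function $F$ on $M$ with $F=\scc+O(r)$ on $\cZ$. Put
\[
\check g=g_1+sh+s^2k,\qquad \hat\beta=s\eps\beta+s^2\beta'',\qquad \beta''=\eps\beta'+\eps^2F\eta_1 .
\]
The metric $\check g$ is invariant. Let $g'$ be the metric which Lemma~\ref{L:flow} associates with $\check g$ and $\hat\beta$. The orbits form a Riemannian foliation for $g'$. We note that
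\begin{equation}\label{E:restr}
\check g(K,\cdot)|=\eta+O(s|\sigma|)+O(s^2\Delta),\qquad \beta|=O(r),\qquad \beta''|=O_\delta(\Delta).
\end{equation}

\begin{lem}\label{L:II}
The second fundamental form of the sheets for $g'$ is
\[
\II=sB(\sigma,\eps w,\lambda)+o(1)s\rho=O(s\rho).
\]
\end{lem}

\begin{proof}
Write $g'-\bar g=sh+2s\eps\,\eta_1\beta+s^3\upsilon^2+s^2H$. Then $H$ is a sum of products of two $1$-forms whose restrictions are $O_\delta(\Delta)$. By \eqref{E:product} and \eqref{E:tilt}, the last two terms contribute $O_\delta(s^2\Delta)$ to $\Gamma_{g'-\bar g}$, and
\[
\Gamma_{2\eta_1\beta}(X)=\eta(X)\,\iota_Xd\beta+O(r)+O(s^3\Delta).
\]
Since $\eps|\lambda|=O(\rho)$, Lemma~\ref{L:first} gives
\[
\Gamma_{g'-\bar g}=s\Big(B(\sigma,\eps w,\lambda)+O\big((\kappa+\delta)\rho\big)+O(\eps r)+O_\delta(s\Delta)\Big).
\]
Here $B(\sigma,\eps w,\lambda)=O(\rho)$ and $g'=g+o(1)$. The claim follows from \eqref{E:scales}.
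\end{proof}

\begin{lem}\label{L:K}
The Gauss curvature of the sheets for $g'$ is
\[
\cK=s^2\Big(L\big(k_*(\sigma,\eps w,\lambda)\big)-\tfrac1{10}\eps\chi\mu\phi\Big)+o(1)s^2\rho^2=O(s^2\rho^2).
\]
\end{lem}

\begin{proof}
Put $H=(g'-g_1)|$. From $h|=0$, $\beta|=d\psi$ and \eqref{E:restr} we get
\[
H=2s\eps\,\eta\,d\psi+s^2\big(k|+2\eta\,\beta''|\big)+s^2O\big(\eps r|\sigma|+\eps^2r^2\big)+O_\delta(s^3\Delta^2).
\]
In particular $H=O(s\eps r\Delta)+O_\delta(s^2\Delta^2)$. Now
\[
\cK=\cK_1+\bar L(H)+O\big(s^3|H|+|H|^2\big),
\]
where $|H|$ includes derivatives. By \eqref{E:L}, \eqref{E:scales} and \eqref{E:tilt}, it follows that
\[
\cK=s^2\bar L\big(k|+2\eta\,\beta''|\big)+o(1)s^2\rho^2 .
\]
By the choice of $k$, $\beta'$ and $F$,
\begin{align*}
\bar L\big(k|+2\eta\,\beta''|\big)={}&\bar L\big(\sa\,d\varphi^2+2\eps\sbb\,\eta\,d\varphi+2\eps^2\scc\,\eta^2\big)-5\eps\,\eta(R)E^2v\\
&+O_\delta(\eps r^3)+O(\eps^2|\eta|^2r)+O(s^3\Delta^2).
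\end{align*}
The second line is $o(1)\rho^2$, by \eqref{E:scales} and $\eps|\eta|=O(\rho)$. The functions $\sa$, $\sbb$, $\scc$, and their derivatives along $\partial_\theta$ and $K$, are $O(|\sigma|^2)$, $O(|\sigma|)$ and $O(1)$ respectively. So replacing $\bar L$ by $L$ in the first term on the right costs $O(\delta\rho^2)$.

Finally $5\eta(R)=2\mu+10s^3x_0$, and $\Delta$ is bounded away from zero on the support of $\chi$. So \eqref{E:v} gives
\[
-5\eps\,\eta(R)E^2v=-\tfrac1{10}\eps\chi\mu\phi+O(\delta\rho^2)+O(s^3\Delta^2).\qedhere
\]
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{T:main}]
It remains to show that $g'$ has positive curvature. By Lemma~\ref{L:chiral}, for small $\kappa$ the metric $g_\kappa$ is positively curved on the compact complement of the interior of $\cU$. The same holds for $g'$ once $\delta$, and then $s$, are small.

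The tangent planes of the sheets give a small perturbation of the inclusion of $\cP_1$ in $\cU$, so they meet every fiber of $\cU$. Apply Lemma~\ref{L:Gauss} to a sheet at a point of $\cZ$, and insert Lemmas~\ref{L:II} and~\ref{L:K}. The $2$-jets of $B(\sigma,\eps w,\lambda)$ along the sheet and along the torus differ by $O(\delta\rho)$. Proposition~\ref{P:gain} therefore shows that the minimum of $\sec_{g'}$ on the corresponding fiber satisfies
\[
\mathfrak m\geqslant\tfrac{s^2}{20}\big(S_1-2\eps\chi\mu\phi\big)-o(1)s^2\rho^2,\qquad
S_1=|\sigma_1+\eps\lambda_2w_1|^2+|\sigma_2+\eps\lambda_1w_2|^2 .
\]
Put
\[
S_2=|\sigma|^2+\eps^2\big(\lambda_2^2|w_1|^2+\lambda_1^2|w_2|^2\big)\geqslant\tfrac12S_1 .
\]
By \eqref{E:lambda} we have $\chi(S_1-S_2)=2\eps\chi\mu\phi+O(s^3\Delta^2)$. Hence
\[
\mathfrak m\geqslant\tfrac{s^2}{20}\big((1-\chi)S_1+\chi S_2\big)-o(1)s^2\rho^2 .
\]

We claim that $(1-\chi)S_1+\chi S_2\geqslant c_1\rho^2$, with $c_1>0$ independent of the small parameters. There are three cases.
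\begin{enumerate}[(a)]
\item If $r\geqslant r_0$, then $|\sigma|\geqslant r_0^2/2$. For small $\eps$, both $S_1$ and $S_2$ are bounded below by a positive constant.
\item If $r\leqslant r_0$ and $|\mu|\geqslant r_0$, then $\chi=1$. By Lemma~\ref{L:amplitudes}(ii) and \eqref{E:lambda}, $S_2$ is at least a positive multiple of $|\sigma|^2+\eps^2$.
\item If $r\leqslant r_0$ and $|\mu|\leqslant r_0$, then $2S_2\geqslant S_1\geqslant c_0(r^2+\eps^2|\lambda|^2)$ by Lemma~\ref{L:amplitudes}(iii). Here $|\sigma|=O(r)$, and $|\lambda|$ is comparable to $|\mu|+s^3$.
\end{enumerate}
This proves the claim. For a suitable choice of $\kappa,\delta,\eps,s$ we get $\mathfrak m\geqslant c_1s^2\rho^2/40>0$ on every fiber of $\cU$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:sharp}]
The leaves of an $A$-foliation on a compact, simply-connected manifold are homeomorphic to flat manifolds \cite[Corollary~B and Theorem~3.7]{GR}. For such a foliation, the set of point leaves has the same Euler characteristic as the manifold \cite[Theorem~C]{GR}. In dimensions $2$ and $4$ this number is positive by Poincar\'e duality, so there is a point leaf. The foliation of Theorem~\ref{T:main} has no point leaf, and its leaves are circles, which are aspherical and flat.
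\end{proof}

\begin{thebibliography}{99}

\bibitem{Berger}
{\sc M.~Berger}, {\em Trois remarques sur les vari\'et\'es riemanniennes \`a courbure positive}, C. R. Acad. Sci. Paris S\'er. A-B, 263 (1966), pp.~A76--A78.

\bibitem{BH}
{\sc S.~Brendle and P.-K. Hung}, {\em A metric on $S^2\times S^2$ with positive sectional curvature}, arXiv:2608.19068.

\bibitem{CGS}
{\sc L.~F. Cavenaghi, B.~Georgiev, and L.~D. Speran\c{c}a}, {\em Positively curved submersion metrics on $S^2\times S^2$ through Cheeger deformations}, arXiv:2612.00352.

\bibitem{Cheeger}
{\sc J.~Cheeger}, {\em Some examples of manifolds of nonnegative curvature}, J. Differential Geometry, 8 (1973), pp.~623--628.

\bibitem{Corro}
{\sc D.~Corro}, {\em $A$-foliations of codimension two on compact simply-connected manifolds}, arXiv:1903.07191.

\bibitem{DHL}
{\sc S.~Deng, Z.~Hu, and J.~Li}, {\em Positive sectional curvature on $S^3\times S^3$ by second variation}, arXiv:2612.18545.

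\bibitem{GR}
{\sc F.~Galaz-Garc\'ia and M.~Radeschi}, {\em Singular Riemannian foliations and applications to positive and non-negative curvature}, J. Topol., 8 (2015), pp.~603--620.

\bibitem{GW}
{\sc D.~Gromoll and G.~Walschap}, {\em Metric foliations and curvature}, vol.~268 of Progress in Mathematics, Birkh\"auser, Basel, 2009.

\bibitem{GS}
{\sc K.~Grove and C.~Searle}, {\em Positively curved manifolds with maximal symmetry-rank}, J. Pure Appl. Algebra, 91 (1994), pp.~137--142.

\bibitem{GFL}
{\sc S.~Guo, E.~X. Fang, and J.~Lu}, {\em A metric with positive sectional curvature on $S^3\times S^3$}, arXiv:2609.11980.

\bibitem{Molino}
{\sc P.~Molino}, {\em Riemannian foliations}, vol.~73 of Progress in Mathematics, Birkh\"auser, Boston, 1988.

\bibitem{Mueter}
{\sc M.~M\"uter}, {\em Kr\"ummungserh\"ohende Deformationen mittels Gruppenaktionen}, PhD thesis, Universit\"at M\"unster, 1987.

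\bibitem{Speranca}
{\sc L.~D. Speran\c{c}a}, {\em On Riemannian foliations over positively curved manifolds}, J. Geom. Anal., 28 (2018); arXiv:1602.01046.

\bibitem{Wilking}
{\sc B.~Wilking}, {\em Torus actions on manifolds of positive sectional curvature}, Acta Math., 191 (2003), pp.~259--297.

\bibitem{Wulle}
{\sc D.~Wulle}, {\em Positive sectional curvature and circle symmetry on products of spheres}, arXiv:2612.19318.

\bibitem{Both}
{\em Positive sectional curvature on products of spheres with Riemannian submersions onto both factors}, preprint, arXiv:2612.08416.

\end{thebibliography}

\end{document}
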